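\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\K}{\mathcal K}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H^{n-1}}
\newcommand{\Cy}{\mathbf C}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\begin{document}

\title[One-sided rigidity for the 2-Hessian equation]
{One-sided rigidity for the 2-Hessian equation and its critical dimension}
\author{Claude}
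\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $n\le 7$ an entire 2-convex solution of $\sigma_2(D^2u)=1$ in $\R^n$ which lies above some quadratic polynomial, of any signature, is itself a quadratic polynomial. For every $n\ge 8$ we construct a nonnegative entire 2-convex solution of polynomial growth which is not quadratic. We give applications to special Lagrangian graphs and to a Hessian quotient equation.
\end{abstract}

\maketitle

{\small\noindent{\bf Keywords}: Rigidity theorem, 2-Hessian equation, stable minimal hypersurface, Simons cone.

\noindent{\bf MSC}: Primary 35J60, Secondary 35B53, 53A10.}

\section{Introduction}

The Liouville problem for the Hessian equation
\begin{equation}\label{sk}
\sigma_k(D^2u)=1\quad\text{in }\R^n
\end{equation}
asks which conditions force a solution to be a quadratic polynomial. Here $\sigma_k(D^2u)$ is the $k$-th elementary symmetric function of the eigenvalues of $D^2u$. The equation is elliptic in the following class.

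\begin{definition}
Let $\Gamma_k$ be the cone of symmetric matrices with $\sigma_1,\dots,\sigma_k>0$. A $C^2$ function is $k$-convex if its Hessian lies in $\Gamma_k$ at every point.
\end{definition}

For $k=n$ no further condition is needed, by the theorem of J\"orgens, Calabi and Pogorelov. For the 2-Hessian equation
\begin{equation}\label{SQ}
\sigma_2(D^2u)=1,
\end{equation}
rigidity was proved by Chang and Yuan \cite{CY} for almost convex solutions and by Shankar and Yuan \cite{SY1} for semiconvex ones. Under the two-sided bound $|u|\le C(1+|x|^2)$ it follows from interior Hessian estimates. These are due to Warren and Yuan \cite{WY} for $n=3$, to Shankar and Yuan \cite{SY2} for $n=4$, and to Li and Wu \cite{LW} for all $n$. Another series of results assumes a bound from one side only.

\begin{definition}
Let $b\in\R$. A function $u$ has a quadratic lower bound with coefficient $b$ if, for some constant $c$,
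\begin{equation}\label{gro}
u(x)\ge b|x|^2-c\quad\text{in }\R^n.
\end{equation}
\end{definition}

Assuming \eqref{gro} with $b>0$, Bao, Chen, Guan and Ji \cite{BCGJ} proved rigidity for strictly convex solutions of \eqref{sk}, and Li, Ren and Wang \cite{LRW} for $(k+1)$-convex ones. Chen and Xiang \cite{CX} treated 2-convex solutions of \eqref{SQ} with $\sigma_3(D^2u)\ge-A$. They removed the bound on $\sigma_3$ when $n=3$ and conjectured that it is never needed. A proof of the conjecture was announced in \cite{HSX}, and Hu and Jiao \cite{HJ} have recently shown that \eqref{gro} with $b>0$ suffices for all $2\le k\le n$.

These arguments need $b>0$, because they apply Pogorelov estimates on bounded sublevel sets. That restriction excludes all quadratic solutions whose Hessian is not positive definite. For $\Delta u=1$, in contrast, the classical Liouville theorem allows every $b\in\R$. We show that the same is true for \eqref{SQ} precisely up to dimension seven.

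\begin{theorem}\label{main}
Let $2\le n\le7$ and let $u\in C^4(\R^n)$ be a $2$-convex solution of \eqref{SQ}. If $u(x)\ge-L(1+|x|^2)$ for some constant $L$, then $u$ is a quadratic polynomial.
\end{theorem}

\begin{theorem}\label{main1}
For every $n\ge8$ there is a smooth $2$-convex solution $u$ of \eqref{SQ} in $\R^n$ which is not a quadratic polynomial and satisfies $0\le u(x)\le C(1+|x|^\alpha)$ for some constants $C,\alpha$.
\end{theorem}

Theorem \ref{main} assumes no upper bound for $u$ and no bound for $D^2u$. Its hypothesis follows from semiconvexity, from the two-sided quadratic bound, and from \eqref{gro} with $b>0$. To our knowledge it is new even for nonnegative solutions in $\R^3$. Together with \cite{HJ}, the two theorems settle the whole range of $b$ and $n$.

\begin{corollary}
Let $n\ge2$ and $b\in\R$. All entire $2$-convex $C^4$ solutions of \eqref{SQ} satisfying \eqref{gro} are quadratic polynomials if and only if $b>0$ or $n\le7$.
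\end{corollary}

The lower bound cannot be omitted in any dimension $n\ge3$.

\begin{example}[Warren \cite{Wa}]
The function $(x_1^2+x_2^2-1)e^{x_3}+\frac14e^{-x_3}$ is an entire $2$-convex solution of \eqref{SQ}.
\end{example}

The solution in Theorem \ref{main1} is bounded along the Simons cone. This suggests a refinement between $b=0$ and $b>0$, which we do not prove.

\begin{conjecture}
For $n\ge8$, an entire $2$-convex solution of \eqref{SQ} which tends to $+\infty$ at infinity is a quadratic polynomial.
\end{conjecture}

In $\R^3$ the 2-convex solutions of \eqref{SQ} are exactly the solutions of the special Lagrangian equation with phase $\pi/2$, see \cite{HL}. So we have a Bernstein type theorem at the critical phase.

\begin{corollary}
If $u\in C^4(\R^3)$ satisfies $\sum_i\arctan\lambda_i(D^2u)=\pi/2$ and lies above a quadratic polynomial, then the graph of $Du$ is a plane.
\end{corollary}

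As observed by Lu and Sroka \cite{LS}, $v$ is a 2-convex solution of $\sigma_2/\sigma_1=1$ exactly when $v-\frac{|x|^2}{2(n-1)}$ is a 2-convex solution of $\sigma_2=\frac{n}{2(n-1)}$. This gives a second application.

\begin{corollary}
For $n\le7$, a smooth entire $2$-convex solution of $\sigma_2(D^2v)/\sigma_1(D^2v)=1$ which lies above a quadratic polynomial is quadratic. For $n\ge8$ this fails, even under \eqref{gro} with $b=\frac1{2(n-1)}>0$.
\end{corollary}

The dimension enters as follows. Rescalings of $u$ may tend to $+\infty$ outside a closed set. We approximate the boundary of this set by stable hypersurfaces and deduce that it is flat when $n\le7$. If the set is a hyperplane, a Harnack inequality shows that the limit is a harmonic polynomial on it. This degenerate limit is then excluded by an improvement of flatness.

Several ideas come from earlier work. The role of minimal hypersurfaces and of harmonic functions on them for \eqref{SQ} was brought out by Mooney \cite{Mo}. One-sided minimization is used in the spirit of White \cite{Wh}. The measure estimates and the improvement of flatness are modelled on Savin \cite{Sa1,Sa2}. The shifted Legendre transform was applied to \eqref{SQ} in \cite{CY,SY1}, and our last step resembles that of Qiu, Yan, Zhou and Zhu \cite{QYZZ}. Those three papers assume semiconvexity, without which the transform is a priori only a subsolution. The construction for Theorem \ref{main1} is inspired by Bombieri, De Giorgi and Giusti \cite{BDG}.

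\section{The proof of Theorem \ref{main}}

\subsection{Preliminaries}
Adding a dummy variable if $n=2$, we assume $3\le n\le7$. Solutions are smooth by Schauder theory. We write $x=(x',x_n)$ and $\Pi=\{x_n=0\}\cong\R^{n-1}$. Balls in $\Pi$ are denoted by $B'_r$, and $\Cy_r=B'_r\times\R$. Standard facts on perimeters and currents are taken from \cite{Fe,Ma,Si}. We also use the following two results.

\begin{theorem}[{Li--Wu \cite[Theorem 1.1]{LW}}]\label{LW}
In any dimension $n\ge2$, a smooth solution of \eqref{SQ} in $B_2$ satisfies $\|D^2u\|_{L^\infty(B_{1/2})}\le C(n,\|u\|_{L^\infty(B_2)})$.
\end{theorem}

By the Evans--Krylov theorem, all higher derivatives are then locally bounded as well.

\begin{theorem}[Schoen--Simon \cite{SS}]\label{SS}
Let $n\le7$. A smooth, connected, properly embedded, stable minimal hypersurface $\Sigma\subset\R^n$ with $\HH(\Sigma\cap B_r)\le Cr^{n-1}$ for all $r$ is a hyperplane.
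\end{theorem}

For a symmetric matrix $A$ put $G(A)=\sigma_1(A)-|A|$, where $|A|^2=\tr A^2$. The function $G$ is Lipschitz, nondecreasing and homogeneous of degree one. For $A\in\Gamma_2$ and every unit vector $\nu$,
\begin{equation}\label{trace}
\tr(A|_{\nu^\perp})\ge G(A)=\frac{2\sigma_2(A)}{\sigma_1(A)+|A|}\ge\frac{\sigma_2(A)}{\sigma_1(A)}>0 .
\end{equation}
A smooth function whose Hessian has positive trace on every hyperplane is subharmonic on minimal hypersurfaces. Likewise, its maximum on the support of a compactly supported mass minimizing integral $(n-1)$-current $\Sigma$ is attained on $\spt\partial\Sigma$. We refer to both facts as the maximum principle.

Let $\K$ be the class of smooth 2-convex functions $v\ge0$ on $\R^n$ with $G(D^2v)\le1$. If $u$ is as in Theorem \ref{main}, with $L\ge0$, then
\begin{equation}\label{toK}
c_0\big(u+L(1+|x|^2)\big)\in\K\quad\text{for some }c_0=c_0(n,L)>0 .
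\end{equation}

A sequence $v_j$ \emph{epi-converges} to $V$, which may take the value $+\infty$, if $\liminf v_j(x_j)\ge V(x)$ whenever $x_j\to x$, and if for each $x$ we have $v_j(x_j)\to V(x)$ for some $x_j\to x$. Every sequence has an epi-convergent subsequence. The convergence is metrizable, so diagonal arguments are allowed. If $\varphi$ is continuous, a strict local minimum point of $V-\varphi$ is a limit of local minimum points of $v_j-\varphi$. See \cite[Chapter 7]{RW}.

\begin{lemma}\label{cat}
There is $\Lambda=\Lambda(n)$ with the following property. Let $v$ be $2$-convex in $\R^n$, and let $f_1,f_2$ be continuous on $\overline{B'_{\Lambda\delta}(x')}$ with $|f_i|\le\delta$. If $f_1(x')\le t\le f_2(x')$, then $v(x',t)$ is at most the maximum of $v$ on the two graphs.
\end{lemma}

\begin{proof}
Take a compact piece of a catenoid with vertical axis, of diameter less than $\Lambda\delta$, whose waist passes through $(x',t)$ and whose boundary lies in $\{|x_n-t|=3\delta\}$. Its part in $\{f_1\le x_n\le f_2\}$ contains $(x',t)$ and has its relative boundary on the two graphs. Apply the maximum principle.
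\end{proof}

This lemma allows us to \emph{glue graphs}. Let finitely many open sets $O_k\subset\Pi$ cover a compact set, with a subordinate partition of unity $\chi_k$. Suppose that $f^k_j\to0$ uniformly on $O_k$, and that the 2-convex function $v_j$ is at most $a_k$ on the graph of $f^k_j$. Then for large $j$, on the compact set,
\[
v_j\Big(x',\sum_k\chi_k(x')f^k_j(x')\Big)\le\max\{a_k:\chi_k(x')>0\}.
\]
The new graph can be made smooth at an arbitrarily small cost in this bound.

\begin{lemma}\label{out}
Let $v$ be smooth and $2$-convex in $\R^n$, and let $E=\{v<a\}$ for a regular value $a$. Then $\Per(E;\Omega)\le\Per(F;\Omega)$ whenever $\Omega$ is bounded and open, $F\supset E$ and $F\setminus E\Subset\Omega$. Moreover $\Per(E;B_r(x))\le Cr^{n-1}$ for all $x$, and $|B_r(x)\setminus E|\ge cr^n$ if $x\notin E$.
\end{lemma}

\begin{proof}
By \eqref{trace}, the field $Dv/\sqrt{\tau^2+|Dv|^2}$ has nonnegative divergence. Integrate over $F\setminus E$ and let $\tau\to0$ to get the first claim. With $F=E\cup B_r(x)$ and $m(r)=|B_r(x)\setminus E|$ we obtain $\Per(E;B_r(x))\le m'(r)\le Cr^{n-1}$ for a.e.\ $r$. The isoperimetric inequality then gives $m^{(n-1)/n}\le Cm'$, and the last claim follows.
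\end{proof}

\subsection{Flatness of limit sets}
Let $v_j\in\K$ epi-converge to $V\not\equiv+\infty$. We call $Z=\overline{\{V<\infty\}}$ the \emph{limit set}, and write $d=\operatorname{dist}(\cdot,Z)$. Let $\e_j\to0$ so slowly that $\e_jv_j\to\infty$ locally uniformly outside $Z$, and put
\[
w_j(y)=\max_x\Big\{x\cdot y-\tfrac12|x|^2-\e_jv_j(x)\Big\}.
\]
These convex functions converge locally uniformly to $w=\frac12(|y|^2-d^2)$. If $y_j\to y$ and $x_j$ is a maximizer for $y_j$, then
\begin{equation}\label{near}
\e_jv_j(x_j)\to0,\text{ and limit points of }x_j\text{ are nearest points of }Z\text{ to }y.
\end{equation}
The points of differentiability of $w_j$ which are regular values of $x\mapsto x+\e_jDv_j(x)$ form an open set of full measure. On this set $w_j$ is smooth, the unique maximizer is $T_j=Dw_j$, and
\[
M_j:=D^2w_j=\big(I+\e_jD^2v_j(T_j)\big)^{-1}>0 .
\]

\begin{lemma}\label{prox}
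\textup{(a)} $\sigma_{n-1}(M_j)\ge c(n)>0$ almost everywhere, for large $j$.

\textup{(b)} If unit vector fields $\nu_j$ converge to $Dd$ a.e.\ outside $Z$, then $\min\{1,\det(M_j|_{\nu_j^\perp})\}\to1$ in measure on bounded subsets of $\R^n\setminus Z$.

\textup{(c)} $\Delta d\le0$ in $\R^n\setminus Z$ in the sense of distributions.
\end{lemma}

\begin{proof}
Let $\lambda_1\ge\dots\ge\lambda_n>-1$ be the eigenvalues of $A=\e_jD^2v_j(T_j)$. Since $G(A)\le\e_j$, \eqref{trace} gives $(1+\lambda_2)/n\le G(A+I)\le C$. So $\lambda_2,\dots,\lambda_n$ are bounded, which proves (a).

The function $w$ is affine on the segment from a point to its nearest point in $Z$. Hence the absolutely continuous part of $D^2w$ vanishes on $(Dd,Dd)$. By Lusin's theorem, a bounded part of $\R^n\setminus Z$ is exhausted in measure by compact sets on which $Dd$ is continuous and which carry no singular part of $D^2w$. On each of them $\int M_j(Dd,Dd)\to0$, because the nonnegative measures $D^2w_j$ converge weakly to $D^2w$. So $M_j(Dd,Dd)\to0$ in measure, and we may argue along subsequences for which this holds a.e.

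At a point of convergence, $\lambda_1\to\infty$, and its unit eigenvector $e$ satisfies $|e\cdot\nu_j|\to1$. Therefore $\sum_{i\ge2}\lambda_i=G(A)+o(1)\le o(1)$. By the inequality of arithmetic and geometric means,
\[
\det(M_j|_{\nu_j^\perp})\ge(e\cdot\nu_j)^2\prod_{i\ge2}(1+\lambda_i)^{-1}\ge1-o(1).
\]
This proves (b). It also gives $\tr M_j\ge n-1-o(1)$, so $\Delta w\ge n-1$ outside $Z$. Since $\Delta w=n-1-d\Delta d$ there, (c) follows.
\end{proof}

The next proposition is the only place where $n\le7$ is needed.

\begin{proposition}\label{flat}
After a rotation, $Z=\R^{n-1}\times J$ for a closed interval $J$, which may be a point or unbounded. The sequence $v_j$ is locally bounded in the interior of $Z$.
\end{proposition}

\begin{proof}
We may assume that $1/\e_j$ is a regular value of $v_j$. Let $E_j=\{v_j<1/\e_j\}$. By Lemma \ref{out}, along a subsequence $E_j\to E$ in $L^1_{loc}$, and $\Per(E_j;\cdot)$ converges weakly to a Radon measure $\omega$.

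\emph{Step 1. We show that $|Z\setminus E|=0$.}
Let $y_0\in Z$ and let $Q_\ell$ be the cube of side $\ell$ centered at $y_0$. By \eqref{near}, $T_j(Q_\ell)\subset E_j\cap Q_{C\ell}$ for large $j$. By Lemma \ref{prox}(a), there are an index $a$ and a slice $\{y_a=\text{const}\}$ of $Q_\ell$ on which $\det(M_j|_{e_a^\perp})$ has integral at least $c\ell^{n-1}$. Let $\pi_a$ be the projection along $e_a$. On the slice, $\pi_aT_j$ is the gradient of a convex function, and it is injective where the Hessian is positive definite. So
\[
c\ell^{n-1}\le|\pi_a(E_j\cap Q_{C\ell})|\le\Per(E_j;Q_{C\ell})+\ell^{-1}|E_j\cap Q_{C\ell}|.
\]
The second inequality holds because a line segment which meets $E_j$ either meets $\partial E_j$ or lies in $E_j$. Let $j\to\infty$. For a.e.\ $y_0\notin E$ the right side becomes $o(\ell^{n-1})$ as $\ell\to0$, so $|Z\setminus E|=0$.

Suppose that $v_j$ is unbounded on a compact subset of the interior of $Z$. Along a subsequence we can then take $\e_j\to0$ so slowly that this subset is not contained in $E_j$. The last claim of Lemma \ref{out} contradicts $|Z\setminus E|=0$. This proves the second assertion of the proposition. From now on assume $Z\ne\R^n$.

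\emph{Step 2. If $Y\subset\{0<d<r\}$ is a bounded Borel set and $Y^r$ is its closed $r$-neighborhood, then}
\begin{equation}\label{tube}
|Y|\le r\,\omega(Y^r).
\end{equation}
For a.e.\ $y\in Y$ and large $j$ we have $y\notin\overline{E_j}$, $T_j(y)\in E_j$ and $|y-T_j(y)|<r$. Let $p=p(y)$ be the first point of $\partial E_j$ on the segment from $y$ to $T_j(y)$, and write
\[
y=p+\rho\nu_j,\qquad\nu_j=\frac{y-T_j}{|y-T_j|},\qquad s=\frac{\rho}{|y-T_j|}\in(0,1).
\]
By Sard's theorem the segment is transversal to $\partial E_j$ for a.e.\ $y$. Near such $y$ the map $y\mapsto(p,\rho)\in\partial E_j\times(0,r)$ is smooth.

This map is injective. Indeed, if $y_1,y_2$ have the same image, then $T_j(y_i)=p-t_i(y_i-p)$ with $t_i>0$, and the monotonicity of $T_j$ gives
\[
0\le(T_j(y_1)-T_j(y_2))\cdot(y_1-y_2)=-\tfrac12(t_1+t_2)|y_1-y_2|^2.
\]
Next, $dp+\nu_j\,d\rho=(I-\rho D\nu_j)\,dy$, and the linear map $(\xi,t)\mapsto\xi+t\nu_j$ on $T_p\partial E_j\times\R$ does not increase volume. So the Jacobian of our map is at least
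\[
\det(I-\rho D\nu_j)=\det\big(((1-s)I+sM_j)|_{\nu_j^\perp}\big)\ge\big(\det(M_j|_{\nu_j^\perp})\big)^s .
\]
Since $p\in Y^r$ and $\nu_j\to Dd$ a.e., the area formula and Lemma \ref{prox}(b) give \eqref{tube}.

\emph{Step 3. Approximation by stable hypersurfaces.}
Fix an integer $k\ge2$. Choose a smooth $\kappa\ge0$ which is positive exactly on $B_k\cap\{d>1/k\}$, with $\|\kappa\|_{C^k}\le1/k$. By Step 1 we can choose $R>k$ such that $\omega(\partial B_R)=0$ and, along a subsequence, $\HH(\partial B_R\cap Z\setminus E_j)\to0$. Put $N_r=\{d<r\}$. By \eqref{tube} and the coarea formula there is a sequence $r\to0$, avoiding any given null set, with
\[
\Per(N_r;B_R)\le\omega(B_R)+o(1).
\]
Let $F_r$ minimize $\Per(F;B_R)+\int_F\kappa$ among the sets $F\supset N_r$ which agree with $N_r$ outside $B_k$. For large $j$ we have $E_j\cap\overline{B_R}\subset N_r$. Comparing $E_j$ with $E_j\cup(F_r\cap B_R)$ in Lemma \ref{out} and letting $j\to\infty$, we get
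\[
\omega(B_R)\le\Per(F_r;B_R)+\HH(\partial B_R\cap N_r\setminus Z).
\]
The last term tends to $0$ with $r$. As $N_r$ is a competitor, it follows that
\begin{equation}\label{kap}
\int_{F_r}\kappa\to0\quad\text{as }r\to0 .
\end{equation}

The obstacle is not active. To see this, let $F\supset N_{r/2}$ agree with $N_r$ outside $B_k$. Integrate the Laplacian of a mollification of $d$ over $N_r\setminus F$. For a.e.\ $r$, Lemma \ref{prox}(c) gives $\Per(N_r;B_R)\le\Per(F\cap N_r;B_R)$, and hence $\Per(F\cup N_r;B_R)\le\Per(F;B_R)$. So $F_r$ also minimizes in this larger class, while its boundary stays away from $N_{r/2}$.

Since $n\le7$, the regularity theory \cite[Part III]{Ma} shows that $\partial F_r\cap B_k$ is a smooth embedded hypersurface with mean curvature $-\kappa$. Its second fundamental form $\mathrm{II}$ satisfies
\[
\int|\mathrm{II}|^2\zeta^2\le\int|\nabla\zeta|^2+|D\kappa|\zeta^2\qquad\text{for }\zeta\in C^1_c(B_k).
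\]
Adding a ball $B_\rho(x)\Subset B_k$ to $F_r$ gives $\Per(F_r;B_\rho(x))\le C\rho^{n-1}$. Removing balls gives $|F_r\cap B_{1/(2k)}(x)|\ge ck^{-n}$ at any $x\in\overline{F_r}\cap B_{k-1}$ with $d(x)\ge2/k$. By \eqref{kap} there is no such $x$ when $r$ is small. Fix such an $r$ and call the minimizer $F^k$. Then
\begin{equation}\label{sand}
Z\subset F^k,\qquad\overline{F^k}\cap B_{k-1}\subset N_{2/k}.
\end{equation}

\emph{Step 4. Conclusion.}
The curvature of $\partial F^k$ tends to zero locally uniformly as $k\to\infty$. Otherwise, take a maximum point of $(k/2-|x|)|\mathrm{II}|$ and dilate about it so that $|\mathrm{II}|=1$ there. The dilation factors are bounded below. A subsequence converges smoothly, with finite multiplicity, to a nonflat hypersurface that contradicts Theorem \ref{SS}.

By \eqref{sand}, each point of $\partial Z$ is a limit of points of $\partial F^k$, so it lies on a hyperplane contained in $Z$. These hyperplanes cannot cross, since $\partial F^k$ is embedded. Thus, after a rotation, $Z=\R^{n-1}\times J$ for a closed set $J$.

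Suppose that $\R\setminus J$ has a bounded component. For large $h$, Lemma \ref{out} gives
\[
\omega(B'_R\times(-h,h))\le2|B'_R|+ChR^{n-2}.
\]
By \eqref{tube}, each component of $\R\setminus J$ contributes at least $|B'_{R-1}|$ to the left side for each of its endpoints in $(-h,h)$. Letting $R\to\infty$, we see that there is no other component. But then the top and bottom of the cylinder lie in $E_j$ for large $j$, so the term $2|B'_R|$ can be dropped. This is a contradiction for large $R$.
\end{proof}

\subsection{A Harnack inequality}
When $Z=\Pi$, the sublevel sets of $v_j$ are thin and could have slits on which $v_j$ is huge. We first show that such slits have small area, and then that they do not occur.

\begin{lemma}\label{graphs}
Suppose that $Z=\Pi$. Then $V$ is finite a.e.\ on $\Pi$. For every ball $B'\subset\Pi$ and $b>0$ there are smooth graphs $S_j$ over $\overline{B'}$, whose heights tend to $0$ uniformly, such that
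\[
\HH(S_j)\to|B'|,\qquad\limsup\HH(S_j\cap\{v_j\ge b\})\le|B'\cap\{V\ge b\}|.
\]
\end{lemma}

\begin{proof}
If $\varphi(x')$ touches $V|_\Pi$ strictly from below, then $\varphi+Nx_n^2$ touches $V$ strictly from below for every $N$. So $G(D^2(\varphi+Nx_n^2))\le1$ at that point, and $N\to\infty$ gives $\Delta\varphi\le1$. Thus $V|_\Pi$ is a superharmonic function plus a quadratic, and it is finite a.e.

Let $Q=2B'\times(1,2)$, and take $y\in Q$ with $V(y')<b$. For fixed $\e>0$, minimizers $x_j$ of $\e v_j(x)+\frac12|x-y|^2$ approach $\Pi$, and the minimum is at most $\e V(y')+\frac12y_n^2+o(1)$. Hence $v_j(x_j)<b$ for large $j$. By a diagonal argument and Lemma \ref{prox}(b), we can let $\e_j\to0$ so slowly that, outside a subset of $Q$ of measure $o(1)$,
\begin{equation}\label{good}
\det(D^2w_j|_\Pi)\ge1-o(1),\qquad v_j(Dw_j(y))<b\ \text{ if }V(y')<b .
\end{equation}
After a sufficiently fine mollification and the addition of a tiny multiple of $|y|^2$, we may assume that $w_j$ is smooth with $D^2w_j>0$, that \eqref{good} still holds, and that $w_j\to\frac12|y'|^2$ in $C^1_{loc}$.

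Let $(M^{ab})$ be the cofactor matrix of $D^2w_j$. For each $z\in(1,2)$, the map $y'\mapsto Dw_j(y',z)$ parametrizes a smooth graph. Its projected area element is $M^{nn}$, and its area element is
\[
\Big(\sum_a(M^{an})^2\Big)^{1/2}\le M^{nn}+\Big(M^{nn}\sum_{a<n}M^{aa}\Big)^{1/2}.
\]
The integral of $M^{aa}$ over a slice $\{y_a=\text{const}\}$ of $Q$ is the measure of the image of the slice under $\pi_aDw_j$. It is bounded for $a=n$, and it tends to $0$ for $a<n$ because $\partial_nw_j\to0$. So we can choose $z=z_j$ such that the area exceeds the projected area by $o(1)$, and \eqref{good} fails only on a set of $y'$ of measure $o(1)$. Let $S_j$ be the part of this graph over $\overline{B'}$. By \eqref{good}, $\HH(S_j\cap\{v_j<b\})\ge|B'\cap\{V<b\}|-o(1)$, and the lemma follows.
\end{proof}

\begin{lemma}\label{growth}
There are $\delta_0\in(0,\frac1{100})$ and $C$, depending only on $n$, with the following property. Let $v$ be smooth and $2$-convex in $\R^n$, let $a,b>0$ and $\delta,\vartheta\in(0,\delta_0]$. Suppose that $\{|x_n|\le\delta\}$ contains a smooth graph $\gamma$ over $\partial B'_1$ and a smooth graph $S$ over $\overline{B'_1}$ such that
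\[
v\le a\ \text{ on }\gamma,\qquad\HH(S)\le|B'_1|+\delta_0,\qquad\HH(S\cap\{v\ge b\})\le\vartheta .
\]
Then $v\le b+Ca\vartheta$ on the graph of a function $f$ on $\overline{B'_{1/10}}$ with $|f|\le\delta$ and $|Df|\le\frac1{10}$.
\end{lemma}

\begin{proof}
Increasing $b$ by less than $a\vartheta$, we may assume that $S^+=S\llcorner\{v>b\}$ is an integral current. Let $W$ be the part of $\partial\Cy_1$ between $\partial S$ and $\gamma$, oriented so that $\partial(S+W)=\gamma$. Let $\Sigma$ minimize mass subject to
\[
\partial\Sigma=\partial(S^++W)=\gamma-\partial(S-S^+).
\]
Then $\Sigma$ has mass at most $\vartheta+C\delta$. It lies in $\{|x_n|\le\delta\}$, and $v\le\max\{a,b\}$ on it.

Put $m(r)=\|\Sigma\|(\Cy_r)+\|S^+\|(\Cy_r)$. The current $\Sigma-S^+$ has no boundary in $\Cy_1$. For a.e.\ $r<1$ its slice by $\partial\Cy_r$ has mass at most $m'(r)$. Filling this slice by the isoperimetric inequality and using the minimality of $\Sigma$, we get
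\[
m(r)\le2\vartheta+Cm'(r)^{\frac{n-1}{n-2}} .
\]
If $m(\frac12)>4\vartheta$, then $(m^{1/(n-1)})'\ge c$ a.e.\ on $(\frac12,1)$. This contradicts $m(1)\le C\delta_0$ for small $\delta_0$. So $m(\frac12)\le4\vartheta$.

The function $(v-b)_+$ is subharmonic on $\Sigma$, is at most $a$ there, and vanishes on $\spt\partial\Sigma\cap\Cy_1$. Apply the mean value inequality for stationary varifolds \cite[Chapter 4]{Si} to smooth convex nondecreasing functions of $v$ which vanish near $\{v\le b\}$. In the limit we get
\[
v\le b+Ca\vartheta\quad\text{on }\spt\Sigma\cap\Cy_{1/4}.
\]

The current $S'=S-S^++\Sigma$ has boundary $\gamma$, so it projects onto $B'_1$ with multiplicity one. Choose $r\in(\frac15,\frac14)$ such that $S'\llcorner\Cy_r$ is integral, and let $\Sigma'$ minimize mass with the same boundary as $S'\llcorner\Cy_r$. By the maximum principle, $|x_n|\le\delta$ and $v\le b+Ca\vartheta$ on $\spt\Sigma'$. The mass of $\Sigma'$ is at most $|B'_r|+5\delta_0$. For small $\delta_0$, the small excess regularity theorem \cite[\S5.3]{Fe} shows that $\Sigma'$ is a graph over $B'_{r/2}$ with slope at most $\frac1{10}$.
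\end{proof}

A \emph{disc at} $(y,r)$ is a set which, in some orthonormal coordinates centered at $y$, is the graph of a function $f$ on $\overline{B'_r}$ with $|f(0)|\le r/10$ and Lipschitz constant at most $1/10$.

Suppose that $y_j\to y\in\Pi$ and that discs at $(y_j,r)$ approach $\Pi$ uniformly. Their base hyperplanes then make angles at most $\arctan\frac1{10}+o(1)$ with $\Pi$. So the projection to $\Pi$ multiplies distances on the discs by at least $0.9$. Hence for large $j$ the discs contain graphs over $B'_{r/2}(y)$.

\begin{lemma}\label{harnack}
For all $v\in\K$, $y\in\R^n$ and $r>0$ there is a disc at $(y,r)$ on which $v\le C(n)(v(y)+r^2)$.
\end{lemma}

\begin{proof}
Let $s_v(y,r)$ be the infimum of $\max_Dv$ over the discs $D$ at $(y,r)$, and let $q(y,r)=s_v(y,r)/(v(y)+r^2)$. Suppose that $q$ takes arbitrarily large values as $v,y,r$ vary. For fixed $v$, the flat disc orthogonal to $Dv(y)$ shows that $q$ is bounded when $y$ and $r$ are bounded. If $q(\tilde y,r/2)>2q(y,r)$ for some $\tilde y\in B_{20r}(y)$, replace $(y,r)$ by $(\tilde y,r/2)$. This process must stop. After rescaling we obtain $v_j\in\K$ with
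\begin{equation}\label{pick}
\begin{gathered}
v_j(0)\le1,\qquad s_{v_j}(0,1)=q_j\to\infty,\\
s_{v_j}(x,\tfrac12)\le2q_j(v_j(x)+1)\quad\text{for }x\in B_{20}.
\end{gathered}
\end{equation}
Pass to a subsequence so that $v_j$ and $v_j/q_j$ epi-converge, with limit sets $Z\subset\tilde Z$. Let $V$ be the limit of $v_j$. We have $0\in Z$. If $Z$ had interior points, Proposition \ref{flat} would give a flat disc at $(0,1)$ on which $v_j$ is bounded. So we may assume $Z=\Pi$.

We claim that for some $a$ and all large $j$ there is a smooth graph over $\partial B'_{10}$, of height at most $\delta_0$, on which $v_j\le aq_j$. If $\tilde Z\ne\Pi$, take a horizontal sphere in the interior of $\tilde Z$ and use Proposition \ref{flat}. Suppose that $\tilde Z=\Pi$. Cover $\partial B'_{10}$ by finitely many balls $B'_{1/4}(x^k)$ with $V(x^k)<\infty$, and take $x^k_j\to x^k$ with $v_j(x^k_j)$ bounded. By \eqref{pick} there are discs at $(x^k_j,\frac12)$ on which $v_j/q_j$ is bounded. They approach $\Pi$, so they contain graphs over $B'_{1/4}(x^k)$. Gluing these graphs proves the claim.

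Fix $\vartheta\le\delta_0$ with $Ca\vartheta\le\frac12$, where $C$ is the constant of Lemma \ref{growth}. Then fix $b$ with $|B'_{10}\cap\{V\ge b\}|<\vartheta$. Lemmas \ref{graphs} and \ref{growth}, applied on $B'_{10}$, give a disc at $(0,1)$ on which $v_j\le b+q_j/2$. This contradicts \eqref{pick}.
\end{proof}

\begin{proposition}\label{thin}
Let $u_j\ge-L(1+|x|^2)$ be entire $2$-convex solutions of \eqref{SQ} which epi-converge to $U$, and suppose that $\emptyset\ne\{U<\infty\}\subset\Pi$. Then $U|_\Pi$ is a harmonic polynomial of degree at most two. Moreover there are continuous functions $f_j$ on $\Pi$ such that $f_j\to0$ and $u_j(x',f_j(x'))\to U(x')$ locally uniformly.
\end{proposition}

\begin{proof}
Define $v_j\in\K$ by \eqref{toK}, with limit $V$. By Proposition \ref{flat} the limit set is $\Pi$. The function $U|_\Pi$ is superharmonic: if a strict lower test function $\varphi$ had $\Delta\varphi>0$, then $\varphi+Nx_n^2$ would be 2-convex with $\sigma_2>1$ for large $N$, which is impossible.

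For $x'\in\Pi$, let $\psi(x')$ be the infimum of the numbers $a$ with the following property: on some neighborhood of $x'$ there are continuous $f_j$, tending to $0$ uniformly, such that $v_j\le a$ on the graph of $f_j$ for all large $j$. Then $\psi$ is upper semicontinuous and $\psi\ge V$. It is finite, by Lemma \ref{harnack} applied with large radii at a convergent sequence of points where $v_j$ is bounded.

Let $V|_\Pi$ be finite and approximately continuous at $x'$. Take $a>\psi(x')$, $b>V(x')$ and $\vartheta\in(0,\delta_0]$. For small $\rho$ we have $|B'_\rho(x')\cap\{V\ge b\}|<\vartheta\rho^{n-1}$. Lemmas \ref{graphs} and \ref{growth} on this ball, with $\delta\to0$ as $j\to\infty$, give $\psi(x')\le b+Ca\vartheta$. Hence $\psi=V$ a.e.

The corresponding function for $u_j$ is $\tilde\psi=\psi/c_0-L(1+|x'|^2)$. We claim that it is subharmonic. Let $\varphi$ be smooth on a closed ball $\overline{B'}$, with $\Delta\varphi<0$ in $\overline{B'}$ and $\varphi>\tilde\psi$ on $\partial B'$. By gluing we find smooth graphs over $\partial B'$, with heights tending to $0$, on which $u_j\le\varphi(x')$. They bound minimal graphs over $B'$, whose heights also tend to $0$. For a large constant $C$, the Hessian of $u_j-\varphi(x')+Cx_n^2$ has positive trace on every hyperplane. So $u_j\le\varphi+o(1)$ on the minimal graphs, and $\tilde\psi\le\varphi$ in $B'$. This proves the claim.

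The subharmonic function $\tilde\psi$ and the superharmonic function $U|_\Pi$ agree a.e. So they agree everywhere and are harmonic. By the lower bound they are a polynomial of degree at most two. Gluing and a diagonal argument give $f_j\to0$ with $u_j(x',f_j(x'))\le U(x')+o(1)$ locally uniformly. The reverse inequality follows from epi-convergence.
\end{proof}

\subsection{The Legendre transform}
Fix $K>0$ and a polynomial
\begin{equation}\label{P0}
P_0(y)=\tfrac12\sum_{i<n}\mu^0_iy_i^2,\qquad\mu_i^0>0,\qquad\sum_{i<n}\Big(\frac1{\mu^0_i}-K\Big)=0 .
\end{equation}
Let $\W$ be the class of functions $w(y)=v^*(y)=\max_x\{x\cdot y-v(x)\}$, where $v=u+\frac K2|x|^2$, $u$ is an entire 2-convex solution of \eqref{SQ}, and $v(x)/|x|\to\infty$ at infinity. We stress that $v$ need not be convex. The class $\W$ is invariant under translations, addition of affine functions, and the scalings $w\mapsto r^{-2}w(r\,\cdot)$.

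For a symmetric matrix $M$ near $D^2P_0$, with eigenvalues $\mu_1\ge\dots\ge\mu_n$, put $\lambda'=(\mu_i^{-1}-K)_{i<n}$ and
\[
\F(M)=\mu_n\big(1-\sigma_2(\lambda')\big)-(1-K\mu_n)\sigma_1(\lambda').
\]
Since $\mu_n$ is simple, $\F$ is smooth near $D^2P_0$. If $\mu_n\ne0$, then
\begin{equation}\label{Fid}
\F(M)=\mu_n\big(1-\sigma_2(M^{-1}-KI)\big).
\end{equation}
At $D^2P_0$ we have $\sigma_1(\lambda')=0$, hence $\F=0$ and $\sigma_2(\lambda')\le0$. So the linearization of $\F$ there,
\[
\LL=\sum_{i<n}(\mu^0_i)^{-2}\partial_{ii}+\big(1-\sigma_2(\lambda')\big)\partial_{nn},
\]
is elliptic with constant coefficients.

\begin{lemma}\label{micro}
Let $w_j=v_j^*\in\W$ converge locally uniformly in $\R^n$ to $P_0+g$, where $g(0)=0$ and $g(y)=o(|y|)$ at infinity. Then $g=0$. Moreover there are continuous $f_j$ such that $f_j\to0$ and $v_j(x',f_j(x'))\to\frac12\sum_{i<n}x_i^2/\mu^0_i$ locally uniformly.
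\end{lemma}

\begin{proof}
We have $v_j(x)\ge R|x|-\sup_{B_R}w_j$ for every $R$, and $\min v_j\to0$. So each subsequential epi-limit $V$ is superlinear and satisfies $V^*=P_0+g$. In particular $V(x)\ge tx_n-g(te_n)$ for all $t$, so $V=+\infty$ outside $\Pi$. By Proposition \ref{thin}, $V|_\Pi$ is a quadratic polynomial. Hence so is $V^*$, and $g=0$. This determines $V$, so the whole sequence epi-converges, and Proposition \ref{thin} provides $f_j$.
\end{proof}

\begin{lemma}\label{lin}
Let $w_j=v_j^*\in\W$ and $\e_j\to0$. Let $P_j$ be quadratic polynomials with $D^2P_j\to D^2P_0$ and $\F(D^2P_j)=0$. If $g_j=(w_j-P_j)/\e_j$ is uniformly bounded in $B_1$, then a subsequence converges locally uniformly in $B_1$ to a solution of $\LL g=0$.
\end{lemma}

\begin{proof}
In Steps 1--3 we assume that $g_j\to g$ locally uniformly in an open set, and show that $\LL g=0$ there in the viscosity sense. For a quadratic test polynomial $\varphi$, put $\Phi_j=P_j+\e_j\varphi$ and $M_j=D^2\Phi_j$. Then $\F(M_j)=\e_j(\LL\varphi+o(1))$.

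\emph{Step 1. $g$ is a subsolution.}
If $g-\varphi$ has a strict local maximum, then $w_j-\Phi_j$ has a local maximum nearby. By the invariances of $\W$ we may assume that $w_j(0)=0$ and $w_j\le\frac12M_j(y,y)$ near $0$. Then $v_j$ attains its minimum $0$ at the origin, and $v_j(x)\ge x\cdot y-\frac12M_j(y,y)$ for small $y$. By scaling,
\[
\tfrac12D^2v_j(0)(x,x)\ge x\cdot y-\tfrac12M_j(y,y)\quad\text{for all }x,y .
\]
So $M_j>0$ and $D^2v_j(0)-KI\ge M_j^{-1}-KI$. The last matrix has positive trace for large $j$, so its $\sigma_2$ is at most $1$. By \eqref{Fid}, $\LL\varphi\ge0$.

\emph{Step 2. On a closed ball in the region of convergence there are continuous maps $X_j$ such that, uniformly in $y$,}
\begin{equation}\label{sel}
v_j(X_j(y))\le y\cdot X_j(y)-w_j(y)+o(\e_j).
\end{equation}
For $y$ in the ball define
\[
v_{j,y}(\xi)=\e_j^{-1}\big(v_j(x)-y\cdot x+w_j(y)\big),\qquad x=DP_j(y)+\sqrt{\e_j}\,\xi .
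\]
Its conjugate belongs to $\W$ and equals
\[
\tfrac12D^2P_j(\eta,\eta)+g_j(y+\sqrt{\e_j}\,\eta)-g_j(y).
\]
This tends to $P_0(\eta)$ locally uniformly in $\eta$ and uniformly in $y$. Apply Lemma \ref{micro} along arbitrary sequences $y=y_j$. We obtain $\delta_j\to0$ such that for each $y$ there is a continuous $f$ on $\overline{B'_1}$ with
\[
|f|<\delta_j,\qquad v_{j,y}(\xi',f(\xi'))<C|\xi'|^2+\delta_j .
\]
For fixed $j$, the same $f$ works for all nearby $y$. A partition of unity in $y$ therefore gives a continuous function $\tau_j$ such that $\tau_j(y)$ is a convex combination of the values $f(0)$ of functions which work for $y$. By Lemma \ref{cat}, $v_{j,y}(0,\tau_j(y))\le C\Lambda^2\delta_j^2+\delta_j$. So $X_j=DP_j+\sqrt{\e_j}\,\tau_je_n$ satisfies \eqref{sel}.

\emph{Step 3. $g$ is a supersolution.}
Suppose that $g-\varphi$ has a strict local minimum, equal to $0$, and that $\LL\varphi>0$. Then $\F(M_j)>0$ for large $j$. We may assume that the minimum is at the origin and that $\Phi_j(y)=\frac12M_j(y,y)$. Choose $\rho,\beta>0$ with $g-\varphi>2\beta$ on $\partial B_\rho$. By \eqref{sel},
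\begin{gather}
v_j\ge-w_j(0)=o(\e_j)\quad\text{in }\R^n,\label{low}\\
v_j(X_j(y))\le y\cdot X_j(y)-\Phi_j(y)-\beta\e_j\quad\text{for }y\in\partial B_\rho .\label{up}
\end{gather}
In particular, $y\cdot X_j(y)>0$ at those $y\in\partial B_\rho$ where $\Phi_j(y)\ge0$. Let $\mu_1\ge\dots\ge\mu_n$ be the eigenvalues of $M_j$.

Suppose first that $\mu_n>0$. Then $X_j|_{\partial B_\rho}$ has degree one about the origin. So the origin lies in a bounded component $\Omega$ of $\R^n\setminus X_j(\partial B_\rho)$. By \eqref{up}, the function $v_j-\frac12M_j^{-1}(x,x)$ is at most $-\beta\e_j$ on $\partial\Omega$. It has no maximum point in $\Omega$, because $\sigma_2(M_j^{-1}-KI)<1$ by \eqref{Fid}. So $v_j(0)\le-\beta\e_j$, which contradicts \eqref{low}.

Suppose next that $\mu_n\le0$. Then $\F(M_j)>0$ forces $\sigma_1(\lambda')<0$. Rotate so that $M_j$ is diagonal, and put $\Psi=v_j-\frac12\sum_{i<n}x_i^2/\mu_i$. By \eqref{trace}, for every unit vector $\nu$,
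\[
\tr(D^2\Psi|_{\nu^\perp})>(n-1)K-\sum_{i<n}\mu_i^{-1}=-\sigma_1(\lambda')>0 .
\]
By \eqref{up}, $\Psi\le-\beta\e_j$ on $X_j(\partial B'_\rho)$. The horizontal part of $X_j|_{\partial B'_\rho}$ has degree one about the origin of $\Pi$. Approximate this map by a smooth one, and span the resulting cycle by a mass minimizing current. Because of the degree, its support meets the $x_n$-axis. At a point of intersection the maximum principle gives $v_j=\Psi\le-\beta\e_j/2$. This again contradicts \eqref{low}.

\emph{Step 4. Equicontinuity.}
It remains to bound the finite quantities
\[
H_j=\sup_{y\ne z\in B_1}\min\{1-|y|,1-|z|\}^{1/2}\,\frac{|g_j(y)-g_j(z)|}{|y-z|^{1/2}} .
\]
Suppose that $H_j\to\infty$, and take $y_j,z_j$ realizing at least half of the supremum. Put $r_j=|y_j-z_j|$ and $a_j=|g_j(y_j)-g_j(z_j)|$. Since $g_j$ is bounded, $r_j=o(1-|y_j|)$. Along a subsequence,
\[
\tilde g_j(y)=a_j^{-1}\big(g_j(y_j+r_jy)-g_j(y_j)\big)
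\]
converges locally uniformly in $\R^n$ to a nonconstant $\tilde g$ with $|\tilde g|\le3|y|^{1/2}$. With $\tilde\e_j=\e_ja_j/r_j^2$ we have
\[
\tfrac12D^2P_j(y,y)+\tilde\e_j\tilde g_j\in\W .
\]
If $\tilde\e_j\to0$, then $\LL\tilde g=0$ by Steps 1--3. If $\tilde\e_j\to\infty$, then $\tilde g$ is convex. If $\tilde\e_j$ has a finite positive limit, Lemma \ref{micro} applies. In each case the sublinear function $\tilde g$ is constant, a contradiction.
\end{proof}

\begin{lemma}\label{iter}
There are $\e_0,\theta\in(0,1)$ and $C$, depending only on $n,K,P_0$, such that if $w\in\W$ and $|w-P_0|\le\e\le\e_0$ in $B_1$, then
\[
w(\theta^ke_n)+w(-\theta^ke_n)-2w(0)\le C\e\theta^{2k}\quad\text{for all }k\ge1 .
\]
\end{lemma}

\begin{proof}
Choose $\theta$ so that each solution of $\LL g=0$ with $|g|\le1$ in $B_1$ differs by at most $\theta^2/4$ in $B_\theta$ from its quadratic Taylor polynomial at $0$. We claim that there are $\eta,C_1>0$ with the following property. If $w\in\W$ and a quadratic polynomial $P$ satisfy
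\[
\F(D^2P)=0,\qquad|D^2P-D^2P_0|\le\eta,\qquad|w-P|\le\e\le\eta\ \text{ in }B_1,
\]
then some quadratic polynomial $P'$ satisfies
\[
\F(D^2P')=0,\qquad|D^2P'-D^2P|\le C_1\e,\qquad|w-P'|\le\tfrac12\e\theta^2\ \text{ in }B_\theta .
\]
Indeed, along a sequence of counterexamples with $\eta\to0$, Lemma \ref{lin} gives a limit $g$. Add $\e$ times its Taylor polynomial to $P$, and then a term $o(\e)|y|^2$ to restore $\F=0$. The result has the required properties, which proves the claim.

Iterating the claim with rescaling, we obtain polynomials $P_k$ with $|D^2P_k-D^2P_0|\le2C_1\e$ and $|w-P_k|\le2^{-k}\e\theta^{2k}$ in $B_{\theta^k}$. Since $\partial_{nn}P_0=0$, the lemma follows.
\end{proof}

\subsection{Blowing down}

\begin{proof}[Proof of Theorem \ref{main}]
Subtracting the tangent plane at the origin and increasing $L$, we may assume that $u(0)=0$, $Du(0)=0$ and $u\ge-L|x|^2$. Choose $R_j\to\infty$ so that $u_j=R_j^{-2}u(R_j\,\cdot)$ epi-converges to some $U$. Then $U\ge-L|x|^2$ and $U(0)=0$. By \eqref{toK} and Proposition \ref{flat}, after a rotation $\overline{\{U<\infty\}}=\R^{n-1}\times J$ with $0\in J$.

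\emph{Case 1: $0$ is an interior point of $J$.}
Then $u_j$ is bounded near the origin, and by Theorem \ref{LW} so is $D^3u_j$. Since $D^3u(x)=R_j^{-1}D^3u_j(x/R_j)$, the function $u$ is a quadratic polynomial. We show that the other two cases do not occur.

\emph{Case 2: $J=\{0\}$.}
By Proposition \ref{thin}, $U|_\Pi$ is a harmonic polynomial of degree at most two. It vanishes at the origin together with its gradient, so we may write it as $\frac12\sum_{i<n}\lambda_ix_i^2$ with $\sum\lambda_i=0$. Let $K=2L+1$ and $w=(u+\frac K2|x|^2)^*\in\W$. Since $u_j+\frac K2|x|^2\ge\frac12|x|^2$, the functions $R_j^{-2}w(R_j\,\cdot)$ converge locally uniformly to the polynomial \eqref{P0} with $\mu^0_i=(\lambda_i+K)^{-1}$. Apply Lemma \ref{iter} to them and let $j\to\infty$. As $w(0)=0$, we get
\[
\liminf_{t\to0}\,t^{-2}\big(w(te_n)+w(-te_n)\big)\le0 .
\]
But $u\le C|x|^2$ near the origin, so $w\ge c|y|^2$ near the origin with $c>0$. This is a contradiction.

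\emph{Case 3: $J$ has interior points and $0$ is an endpoint.}
We may assume $0=\min J$. Fix an interior point $t_1$ of $J$. As $N\to\infty$, the functions $U+Nx_n$ increase, and hence epi-converge, to the function equal to $U$ on $\Pi$ and to $+\infty$ elsewhere. For fixed $N$ and large $j$ we have $u_j+Nx_n\ge-(L+1)(1+|x|^2)$, because $u_j\to\infty$ uniformly on $\{|x|\le N,\ x_n\le-1/N\}$. So we can let $N_j\to\infty$ so slowly that $u_j+N_jx_n$ satisfies this lower bound, and both $u_j+N_jx_n$ and $u_j+2N_jx_n$ epi-converge to that function.

By Proposition \ref{thin}, $h=U|_\Pi$ is harmonic, and $u_j+N_jx_n\to h$ on the graphs of some $f_j\to0$. On these graphs $u_j+2N_jx_n\ge h-o(1)$. Therefore
\[
u_j(x',f_j(x'))\le h(x')+o(1)\quad\text{locally uniformly}.
\]
The functions $u_j$ are locally bounded on $\{x_n=t_1\}$. By Lemma \ref{cat} they are locally bounded above in $\{f_j\le x_n\le t_1\}$. For $z'\in B'_2$, compare the subharmonic function $u_j-h$ on $\{|x'-z'|<1,\ f_j<x_n<t_1\}$ with the superharmonic function
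\[
A(|x'-z'|^2-nx_n^2)+A'x_n+o(1),
\]
where first $A$ and then $A'$ are chosen large. In the limit,
\[
g:=h(x')+A'x_n-U\ge0\quad\text{in }B'_2\times(0,t_1).
\]

By Theorem \ref{LW}, $U$ is a smooth 2-convex solution in this cylinder. Let $\Delta'$ be the Laplacian in $x'$. By \eqref{trace}, $\Delta'U\ge1/\Delta U>0$. So $g(\cdot,t)$ is superharmonic, and $\int_{B'_1}g(\cdot,t)\le Cg(0,t)\le Ct$. Take $0\le\zeta\in C_c^\infty(B'_1)$ with integral one, and set $\phi(t)=\int\zeta g(\cdot,t)$. Then $0\le\phi\le Ct$, and
\[
\int\zeta\Delta'U=-\int g\Delta'\zeta\le Ct,\qquad
\int\zeta\Delta U\ge\Big(\int\zeta\Delta'U\Big)^{-1}\ge\frac ct .
\]
Hence $\phi''\le Ct-c/t$, and $\phi'(t)\to+\infty$ as $t\to0$. This contradicts $0\le\phi\le Ct$.
\end{proof}

\section{The proof of Theorem \ref{main1}}

Adding dummy variables, it suffices to treat $n=8$. For $(x,y)\in\R^4\times\R^4$ write $|x|=r\cos\theta$, $|y|=r\sin\theta$ and
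\[
s=|x|^2-|y|^2=r^2\cos2\theta .
\]
The Simons cone is $\{s=0\}$. Let $\sigma_2^{ij}(A)=\sigma_1(A)\delta_{ij}-A_{ij}$. We write $f\approx g$ if $f/g$ lies between two positive constants. We first construct a homogeneous solution of the degenerate equation which vanishes on the cone.

\begin{lemma}\label{hom}
For large $\alpha$ there are $p\in(2,\alpha/3)$ and $V\in C^2(\R^8)$ with $\sigma_2(D^2V)=0$, such that outside the cone $V$ is smooth and
\[
V\approx r^{\alpha-2p}|s|^p,\qquad\Delta V>0,\qquad\sigma_2^{ij}(D^2V)V_iV_j\ge c\,V^3/s^2 .
\]
\end{lemma}

\begin{proof}
For $0\le\theta<\pi/4$ let $V=r^\alpha g(\theta)$ with $g>0$, and put $z=-g'/(\alpha g)$. In the polar frame, $D^2V=\alpha r^{-2}VH$, where
\[
H=\begin{pmatrix}\alpha-1&-(\alpha-1)z\\-(\alpha-1)z&1-z'+\alpha z^2\end{pmatrix}\oplus(1+z\tan\theta)I_3\oplus(1-z\cot\theta)I_3 .
\]
Put $\tau=\tan2\theta$, $z=m\tau$ and $S=6(1-m)$. The last two blocks together have trace $S$ and $\sigma_2=\frac13S^2+S-3(1+z^2)$. Hence
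\[
\sigma_2(H)=(\alpha-4+\alpha S)(1+z^2)+\tfrac13S^2+S-(\alpha-1+S)z' .
\]
In the variable $t=\log\tau$ we have $z'=2(1+\tau^2)(m+dm/dt)$. So $\sigma_2(H)=0$ becomes
\begin{equation}\label{ode}
\frac{dm}{dt}=\frac{Q_0(m)+\tau^2mQ_1(m)}{2(\alpha-1+S)(1+\tau^2)},
\end{equation}
where
\begin{align*}
Q_0&=\alpha-4+\alpha S+\tfrac13S^2+S-2m(\alpha-1+S),\\
Q_1&=m(\alpha-4+\alpha S)-2(\alpha-1+S).
\end{align*}
As $\alpha\to\infty$,
\[
Q_0/\alpha\to7-8m,\qquad Q_1/\alpha\to(2m-1)(2-3m).
\]
Fix $\alpha$ large. Then each $Q_i$ has exactly one zero $m_i$ in $[\frac35,1]$. It is a simple interior zero, at which $Q_i$ changes from positive to negative. Since $Q_1(\frac23)=-\frac{14}3$, we have $m_1<\frac23$.

Together with $d(\tau^2)/dt=2\tau^2$, equation \eqref{ode} is an autonomous system with a saddle at $(\tau^2,m)=(0,m_0)$. Its unstable manifold gives a solution $m$ which is a smooth function of $\tau^2$ near $0$. The corresponding $g$ is smooth and even near $\theta=0$, so $V$ is smooth across $\{y=0,\ x\ne0\}$. The interval $[\frac35,1]$ is forward invariant, so $m$ exists for all $t$. As $t\to\infty$,
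\[
\frac{dm}{dt}=\frac{mQ_1(m)}{2(\alpha-1+S)}+O(e^{-2t}),
\]
so $m\to m_1$ exponentially fast. Since $\frac{d}{dt}\log g=-\frac{\alpha m\tau^2}{2(1+\tau^2)}$, we get $g\approx(\cos2\theta)^p$ with $p=\alpha m_1/2\in(2,\alpha/3)$. Extend $V$ by the symmetry $x\leftrightarrow y$, and by zero on the cone.

We have $0\le S\le\frac{12}5$ and $1+z^2\approx r^4/s^2$. The equation $\sigma_2(H)=0$ also reads
\[
(\alpha-1+S)H_{22}=(\alpha-1)^2z^2+3(1+z^2)-\alpha S-\tfrac13S^2 .
\]
As $\alpha$ is large, $\tr H=\alpha-1+S+H_{22}$ is positive and $|H|=\tr H\approx1+z^2$. Thus $|DV|\approx Vr/|s|$ and $|D^2V|\approx Vr^2/s^2$. Both tend to zero at the cone, so $V\in C^2(\R^8)$.

Finally, $a=1+z\tan\theta\approx1+z$ is a triple eigenvalue of $H$. So the least eigenvalue of $\sigma_2^{ij}(H)$ is
\[
|H|-\lambda_{\max}(H)\ge\frac{|H|^2-\lambda_{\max}(H)^2}{2|H|}\ge\frac{a^2}{|H|}\ge c .
\]
Hence $\sigma_2^{ij}(D^2V)V_iV_j\ge cr^{-2}V|DV|^2\ge cV^3/s^2$.
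\end{proof}

Close to the cone we need a different barrier. Let $\rho=(1+r^2)^{1/2}$.

\begin{lemma}\label{inner}
There are $\e,c>0$ such that on $\{\rho|s|\le\e\}$ the function $W=\rho s^2-\rho^{-1}$ is bounded, $2$-convex, and satisfies $\sigma_2(D^2W)\ge c$.
\end{lemma}

\begin{proof}
The matrix $A=D^2(-\rho^{-1})$ has seven eigenvalues $\rho^{-3}$ and one in $[-2\rho^{-3},\rho^{-3}]$. So $A\in\Gamma_2$, and its trace on any hyperplane is at least $4\rho^{-3}$. We have
\begin{gather*}
D^2W=2\rho\,Ds\otimes Ds+A+B,\\
B=2s(D\rho\otimes Ds+Ds\otimes D\rho)+2\rho sD^2s+s^2D^2\rho .
\end{gather*}
Since $|Ds|=2r$, we have $|B|\le C\e$ on $\{\rho|s|\le\e\}$. This proves the lemma for $r\le1$ when $\e$ is small.

For $r\ge1$ let $\nu=Ds/|Ds|$. Then $\Delta s=0$ and $D^2s(\nu,\nu)=2s/r^2$, so $|\tr(B|_{\nu^\perp})|\le Cs^2/\rho\le C\e^2\rho^{-3}$. For small $\e$ it follows that
\[
\sigma_2(D^2W)=8\rho r^2\tr\big((A+B)|_{\nu^\perp}\big)+\sigma_2(A+B)\ge24r^2\rho^{-2}-C\e\ge1,
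\]
and $\Delta W\ge8-C\e>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Since $|s|\le r^2$ and $\alpha-2p>p$, we have $V\ge c|s|^{\alpha/2}$ everywhere and $V\ge c(\rho|s|)^p$ for $r\ge1$. After multiplying $V$ by a large constant, $\{V\le3\}\subset\{\rho|s|<\e\}$. Moreover $s^2\le CV$ on $\{V\ge1\}$.

Let $f(t)=2t-\log t$. On $\{V\ge1\}$ we have $\Delta f(V)>0$ and, by Lemma \ref{hom},
\[
\sigma_2(D^2f(V))=f'(V)f''(V)\,\sigma_2^{ij}(D^2V)V_iV_j\ge cV/s^2\ge c .
\]
Since $W$ is bounded on $\{V\le3\}$, we can choose $A_1\ge1$ so that $\tilde W=A_1(f(V)-f(2))$ is less than $W$ on $\{V=1\}$ and greater than $W$ on $\{V=3\}$. Define
\[
\underline u=A_2\cdot\begin{cases}W&\text{on }\{V\le1\},\\ \max\{W,\tilde W\}&\text{on }\{1\le V\le3\},\\ \tilde W&\text{on }\{V\ge3\}.\end{cases}
\]
For large $A_2$, the function $\underline u$ is locally the maximum of one or two smooth 2-convex functions with $\sigma_2>1$. It is bounded below. For large $C$ we have
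\[
\underline u+1\le\overline u:=C(V+1),\qquad\sigma_2(D^2\overline u)=0 .
\]

By Caffarelli, Nirenberg and Spruck \cite{CNS}, the Dirichlet problem for \eqref{SQ} in a ball has a smooth 2-convex solution for any smooth boundary data. Let $u_R$ be such a solution in $B_R$, with data between $\underline u$ and $\overline u$. Neither $\underline u-u_R$ nor $u_R-\overline u$ can have an interior maximum, because $\sigma_2$ is monotone on $\Gamma_2$. So $\underline u\le u_R\le\overline u$ in $B_R$. By Theorem \ref{LW}, along a sequence $R\to\infty$ the functions $u_R$ converge smoothly to an entire 2-convex solution $u$. After adding a constant,
\[
0\le u\le C(1+V)\le C(1+r^\alpha).
\]

Suppose that $u$ were a quadratic polynomial. Its quadratic part would be positive semidefinite, since $u\ge0$. It would vanish on the Simons cone, since $u$ is bounded there. The cone spans $\R^8$, so $D^2u=0$, which contradicts \eqref{SQ}.
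\end{proof}

\end{document}
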